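\documentclass[tbtags,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\A{\mathbb{A}}
\def\HH{\mathbb{H}}
\def\DD{\mathbb{D}}
\def\T{\mathbb{T}}
\def\C{\mathcal{C}}
\def\En{\mathcal{E}}
\def\n{\mathbf{n}}
\def\cc{\mathsf{c}}
\def\s{\mathsf{s}}
\def\de{\delta}
\def\eps{\varepsilon}
\def\w{\omega}
\def\CR{\mathrm{CR}}
\def\CLE{\mathrm{CLE}}
\def\SLE{\mathrm{SLE}}
\def\f{\mathrm{f}}
\def\Im{\operatorname{Im}}

\title{The Ashkin--Teller magnetisation field\\ and the Gaussian free field}
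\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that at every point of the critical line of the square-lattice Ashkin--Teller model, the magnetisation fields converge jointly with the height function when normalised by their one-point function. The limits are signed sums of area measures of $\CLE_4$ carpets of the limiting Gaussian free field. This extends a theorem of Alcalde L\'opez, Heeney and Lis from the Ising point to the whole line, and proves their conjecture up to a slowly varying factor in the normalisation. We also compute the scaling limit of every spin correlation function in a Jordan domain, as a theta series attached to a hyperelliptic curve.

The lattice results take as input the convergence of the Ashkin--Teller currents, proved in a recent preprint of OpenAI. The formula for the correlations is derived in the continuum, by following a twisted partition function along the level lines of the free field.
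\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Ashkin--Teller} (AT) model consists of two Ising models coupled by a four-spin interaction. It has a line of critical points, whose scaling limits are expected to be orbifolds of the free boson \cite{Zam,DVV}. In this description the height function of the model is a \emph{Gaussian free field} (GFF). Each of the two spins is a \emph{twist field}, a non-local observable around which the GFF changes sign.

At one point of the line the interaction vanishes. There, Alcalde L\'opez, Heeney and Lis \cite{AHL} built the magnetisation fields out of the GFF itself. They attach independent signs to the $\CLE_4$ carpets appearing in an iteration of two-valued sets, and add up the signed area measures of these carpets. They conjectured that the same construction, with one parameter changed, gives the magnetisation field on the entire critical line \cite[Conjecture 1.3]{AHL}. Aru and Lupu \cite{AL} proposed this representation independently, and computed its two-point function.

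In this work we establish the representation on the whole line, and we compute its correlation functions of all orders.

\subsection{Main results}

The AT model on a finite graph gives a pair of spin configurations $(\sigma,\tilde\sigma)$ the weight
\[
\prod_{uv}\exp\big(J(\sigma_u\sigma_v+\tilde\sigma_u\tilde\sigma_v)+U\sigma_u\sigma_v\tilde\sigma_u\tilde\sigma_v\big).
\]
We fix a point of the \emph{critical line} $\sinh(2J)=e^{-2U}$, $J\geq U$, and put
\[
\cc=\coth(2J)\in(1,2],\qquad g=\tfrac8\pi\arcsin(\cc/2)\in(\tfrac43,4],\qquad L=\pi\sqrt g .
\]
The Ising point is $g=2$ and the four-state Potts point is $g=4$.

Let $D$ be a bounded Jordan domain. Let $D_\de\subset\de\Z^2$ be simple lattice polygons which eventually contain each compact subset of $D$, and whose boundaries converge to $\partial D$ uniformly as parametrised loops. We write $(\sigma,\tilde\sigma)$ for the model on $D_\de$ with both spins equal to $+1$ on the boundary. We write $(\sigma^\dagger,\tilde\sigma^\dagger)$ for the model with free boundary conditions on the weak dual of $D_\de$. Section \ref{sec:coupling} recalls how they are coupled with a height function $H_\de$ and two currents $\n,\n^\dagger$. Spins are viewed as piecewise constant functions, and are normalised by
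\[
a_\de=\langle\sigma_0\rangle^+_{\DD_\de},
\]
where $\DD_\de$ is the union of the faces contained in the unit disc $\DD$.

\medskip\noindent\textbf{The continuum fields.} Let $h$ be the zero-boundary GFF in $D$, with covariance $G_D(x,y)\sim-\log|x-y|$, and let $\lambda=\pi/2$. We write $\A_{-a,b}$ for its two-valued sets \cite{ASW,AS} and call their complementary components \emph{holes}. We say that a domain $O$ is at \emph{height} $v$ if the field there is $v$ plus a zero-boundary GFF $h^O$. Start with the field $h+u$ in $D$, at height $u$, and apply the following rule repeatedly in every hole.
\begin{itemize}
\item If $v\in L\Z$, take the \emph{carpet} $\A_{-2\lambda,2\lambda}(h^O)$ and give it the \emph{label} $(-1)^{v/L}$.
\item If $kL<v<(k+1)L$ with $k\in\Z$, take the \emph{barrier} $\A_{kL-v,(k+1)L-v}(h^O)$.
\end{itemize}
The choice $u=0$ is the iteration $(+)$, and $u=-L/2$ is the iteration (free).

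Each carpet is a $\CLE_4$ carpet in its domain $O$. It carries the box-counting measure of \cite[Theorem 1.6]{AHL}, which is the conformally covariant measure of \cite{MS}. We normalise this measure to have conditional mean $\CR(z,O)^{-1/8}dz$, where $\CR$ is the conformal radius. List the carpets of each iteration by decreasing diameter, with measures $\mu_k^+,\mu_k^\f$ and labels $\tau_k^+,\tau_k^\f$. The index $0$ is reserved for the \emph{boundary carpet}, the first one in $(+)$. With independent fair signs $\xi_k^+,\xi_k^\f$, set
\begin{equation}\label{eq:fields}
\begin{aligned}
\Phi^+&=\mu_0^++\sum_{k\geq1}\xi_k^+\mu_k^+,&\qquad\tilde\Phi^+&=\mu_0^++\sum_{k\geq1}\xi_k^+\tau_k^+\mu_k^+,\\
\Phi^\f&=\sum_{k\geq1}\xi_k^\f\mu_k^\f,&\tilde\Phi^\f&=\sum_{k\geq1}\xi_k^\f\tau_k^\f\mu_k^\f .
\end{aligned}
\end{equation}

\begin{theorem}[Four AT fields from one GFF]\label{thm:field}
Fix any point of the critical line and any $s<-1/8$. The series \eqref{eq:fields} converge almost surely and in $L^2$ in $H^s_{\rm loc}(D)$. As $\de\to0$,
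\[
\big(H_\de,\ a_\de^{-1}\sigma,\ a_\de^{-1}\tilde\sigma,\ a_\de^{-1}\sigma^\dagger,\ a_\de^{-1}\tilde\sigma^\dagger\big)\overset{(d)}{\longrightarrow}\big(h/L,\ \Phi^+,\ \tilde\Phi^+,\ \Phi^\f,\ \tilde\Phi^\f\big),
\]
jointly with the convergence in Theorem \ref{thm:currents}, the spin fields converging in $H^s_{\rm loc}(D)$. Moreover $a_{\de/r}/a_\de\to r^{-1/8}$ for every $r>0$. In particular $a_\de=\de^{1/8+o(1)}$.
\end{theorem}

\noindent\textbf{The correlation functions.} Let $X=(x_1,\dots,x_n)$ be distinct points of $D$, and let $z_1,\dots,z_n$ be their images under a conformal map onto $\HH$. Consider the hyperelliptic curve
\[
y^2=\prod_{j=1}^n(z-z_j)(z-\bar z_j),
\]
with the branch $y>0$ on $\R$. Put $\nu_+=0$ and $\nu_\f=1/2$. For $\bullet\in\{+,\f\}$ and a real polynomial $R$ of degree at most $n-2$, let
\[
m_j(R)=\nu_\bullet+\Im\int_0^{z_j}\frac{R(z)\,dz}{y}.
\]
Let $\Lambda^\bullet$ be the set of $R$ for which every $m_j(R)$ is an integer, for every path of integration in $\HH$. The parity of $m_j(R)$ then does not depend on the path. The set $\Lambda^\bullet$ does not depend on $g$. It is a translate of a lattice of rank $n-1$, except that $\Lambda^\f$ is empty for odd $n$. For $S\subset\{1,\dots,n\}$ define
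\begin{align}
\Theta^\bullet_{g,S}(X)&=\sum_{R\in\Lambda^\bullet}(-1)^{\sum_{j\in S}m_j(R)}\exp\Big(-\frac{\pi g}4\int_{\HH}\frac{|R(z)|^2}{|y|^2}\,d^2z\Big),\label{eq:theta}\\
\mathcal I_D(X)&=\prod_j\CR(x_j,D)^{-1/8}\Big(2^{-n}\sum_{e\in\{\pm1\}^n}\exp\Big(-\frac12\sum_{i<j}e_ie_jG_D(x_i,x_j)\Big)\Big)^{1/2}.\notag
\end{align}

\begin{theorem}[Scaling limit of all spin correlations]\label{thm:corr}
Fix any point of the critical line. For $+$ or free boundary conditions and lattice points $x_j^\de\to x_j$,
\begin{equation}\label{eq:corr}
\lim_{\de\to0}a_\de^{-n}\Big\langle\prod_{j\notin S}\sigma_{x_j^\de}\prod_{j\in S}\tilde\sigma_{x_j^\de}\Big\rangle^\bullet_{D_\de}=\mathcal I_D(X)\,\frac{\Theta^\bullet_{g,S}(X)}{\Theta^+_{2,\emptyset}(X)} .
\end{equation}
\end{theorem}

For $n=2$, let $D$ minus the hyperbolic segment $[x_1,x_2]$ be conformally equivalent to $\{e^{-T}<|z|<1\}$. Then $\Theta^+_{g,\emptyset}=\sum_{m\in\Z}e^{-\pi^2gm^2/(2T)}$ is a Jacobi theta function.

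Formula \eqref{eq:corr} comes from a statement about the GFF alone. Let $\C^\eps(x)$ be the first carpet of the iteration whose loop around $x$ lies in $\bar B(x,\eps)$. Write $\sigma^\eps(x)$ for its sign, which is $+1$ for the boundary carpet, and $\tilde\sigma^\eps(x)$ for the product of its sign and label. Let $p(\eps)$ be the probability that the $\CLE_4$ loop around $0$ in $\DD$ lies in $\bar B(0,\eps)$.

\begin{theorem}[Correlations of the iterated two-valued sets]\label{thm:cont}
For every $g>1$ and either iteration,
\[
\lim_{\eps\to0}p(\eps)^{-n}\,\E\Big[\prod_{j\notin S}\sigma^\eps(x_j)\prod_{j\in S}\tilde\sigma^\eps(x_j)\Big]
\]
exists and equals the right-hand side of \eqref{eq:corr}.
\end{theorem}

\begin{remark}
In \cite{AHL} the conjectured normalisation is the pure power $\de^{1/8}$. We prove that $\de^{-1/8}a_\de$ is slowly varying, but not that it converges. Theorem \ref{thm:field} shows that this single question is all that separates our result from the literal conjecture. At $g=4$ convergence is not expected, because of logarithmic corrections \cite{CNS}.
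\end{remark}

\subsection{Further discussion and context}

For $g=2$, the correlations were obtained by Chelkak, Hongler and Izyurov \cite{CHI}, the field by Camia, Garban and Newman \cite{CGN}, and the decomposition \eqref{eq:fields} in \cite{AHL}, with convergence in $H^s_{\rm loc}$ for $s<-1$. The convergence of the series for $g\neq4$ is \cite[Proposition 1.13]{AHL}.

Away from the Ising point, the height function has recently been shown to converge to the GFF \cite{DKLM,ADHLM1,OAI}. The preprint \cite{OAI} also identifies the limit of the currents on the whole line. It leaves out the area measures and the magnetisation fields. At $g=4$, Chen and Xia \cite{CX} obtained the full-plane field and its correlations, and Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM2} proved conformal invariance. We therefore make no claim of priority for convergence at that endpoint. A manuscript on the AT model is announced in \cite{ADHLM2}; we have not seen it.

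In physics, twist correlations are expressed as a determinant times a sum over classical solutions \cite{Zam,DFMS,DVV}, and \eqref{eq:corr} has this form. The closest rigorous result is that of Aru and Lupu \cite{AL}. They treat two points in the continuum, using loop soups, gauge-twisted free fields and a sum over boundary conditions. Theorem \ref{thm:cont} covers any number of points, by a different method.

\subsection{About the proof}

We use two convergence theorems. The first is the main theorem of \cite{OAI}, which is an unrefereed preprint. Theorems \ref{thm:field} and \ref{thm:corr} depend on it for $U\neq0$. Theorem \ref{thm:cont} needs only the case $U=0$, which is due to Duminil-Copin, Lis and Qian \cite{DLQ}; see \cite[Theorem 1.14]{AHL}.

\begin{theorem}[Convergence of the currents \cite{OAI}]\label{thm:currents}
At each point of the critical line, the height $H_\de$, the clusters of $\n^\dagger$ and the clusters of $\n$ converge jointly in law. The limits are $h/L$, the barriers of $(+)$ and the barriers of (free). The height converges in $H^s_{\rm loc}(D)$ for $s<-1$. The limiting collections have finitely many members of diameter greater than any $\rho>0$. Convergence of a collection means that, for each $\rho>0$, eventually every discrete or limiting member of diameter greater than $\rho$ is within Hausdorff distance $\rho$ of a member of the other collection. The boundary cluster of $\n$ converges to the first barrier of (free).
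\end{theorem}

\begin{theorem}[Ising correlations \cite{CHI}]\label{thm:CHI}
For $U=0$, one has $a_\de^{-n}\langle\sigma_{x_1^\de}\cdots\sigma_{x_n^\de}\rangle^+_{D_\de}\to\mathcal I_D(X)$.
\end{theorem}

The proof then has three parts.
\begin{itemize}
\item We replace a spin by the spin of the outermost circuit around it in a small ball. The ratio estimate behind this follows \cite{GPS,Cam,AHL}. We need no a priori critical exponent. The value $1/8$ is transported from the Ising point, because $\CLE_4$ does not depend on $g$.
\item Spin correlations depend on which points are separated by a current. Hausdorff convergence does not detect this, since a cluster may have microscopic gaps. We rule out such gaps by adding a circuit far away, which would turn one cluster into two touching ones.
\item We show that the partition function of a circle-valued twisted GFF is a martingale along suitable level lines. When the domain is cut, exactly those topological sectors survive that respect the parity rule of the spin model. Partition functions as $\SLE$ martingales go back to \cite{Dub}, and the use of Hadamard's formula to \cite{IK}.
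\end{itemize}

\noindent\textbf{Outline.} Section \ref{sec:coupling} recalls the discrete coupling, and Section \ref{sec:prop} proves the lattice estimates. Theorem \ref{thm:field} is proved in Section \ref{sec:conv}, and Theorems \ref{thm:corr} and \ref{thm:cont} in Section \ref{sec:corr}.

\section{The discrete coupling}\label{sec:coupling}

The coupling is that of \cite{Lis,AHL}. Place spins $\tau$ on the vertices of $D_\de$, equal to $+1$ on the boundary, and spins $\tau^\dagger$ on its faces. Boundary edges belong to $\n$. Every other edge $e$, with dual edge $e^\dagger$, is in one of three states. The weight of a configuration is the product of the following factors, and it is zero if both spins disagree at some edge.
\begin{center}
\begin{tabular}{l|ccc}
 & $e\in\n$ & $e^\dagger\in\n^\dagger$ & neither\\\hline
$\tau$ agrees on $e$, $\tau^\dagger$ agrees on $e^\dagger$ & $\cc-1$ & $\cc-1$ & $2-\cc$\\
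only $\tau^\dagger$ disagrees & $1$ & $0$ & $0$\\
only $\tau$ disagrees & $0$ & $1$ & $0$
\end{tabular}
\end{center}
The height $H_\de$ vanishes on the boundary, and $H_\de(v^\dagger)-H_\de(v)=\frac12\tau_v\tau^\dagger_{v^\dagger}$ when the vertex $v$ is incident to the face $v^\dagger$. Thus $\tau=(-1)^{H_\de}$ and $\tau^\dagger=(-1)^{H_\de-1/2}$. Let
\[
\w=\{e:e^\dagger\notin\n^\dagger\},\qquad\w^\dagger=\{e^\dagger:e\notin\n\}.
\]
Let $\sigma$ be an independent fair sign on each cluster of $\w$, except that the boundary cluster gets $+1$. Let $\sigma^\dagger$ be an independent fair sign on each cluster of $\w^\dagger$. Put $\tilde\sigma=\sigma\tau$ and $\tilde\sigma^\dagger=\sigma^\dagger\tau^\dagger$.

Write $\xi^\pm(\tau)$ for the edges with both spins $\pm1$, and $\xi(\tau)$ for their union. After summing over $\n$, the weights depend on $\tau^\dagger$ only through the constraint that it is constant on the clusters of $\n^\dagger$. So, given $(\tau,\w)$, these clusters carry independent fair signs $\tau^\dagger$. Euler's formula then gives $(\tau,\w)$ the weight
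\begin{equation}\label{eq:law}
\mathbf 1\{\w\subset\xi(\tau)\}\ 2^{k(\w)+|\w|}\,(\cc-1)^{|\xi(\tau)\setminus\w|},
\end{equation}
where $k(\w)$ counts clusters. In the same way, given $(\tau^\dagger,\w^\dagger)$, the non-boundary clusters of $\n$ carry independent fair signs $\tau$, and $(\tau^\dagger,\w^\dagger)$ has the weight \eqref{eq:law} with no boundary condition.

Summing over $\w$ gives $(\sigma,\tau)$ the weight $\prod_{uv\in\xi(\tau)}(\cc+\sigma_u\sigma_v)$. As $\cc\pm1=e^{2U\pm2J}$, both $(\sigma,\tilde\sigma)$ and $(\sigma^\dagger,\tilde\sigma^\dagger)$ are AT models.

For a polygon $\Omega$, let $\P^\pm_\Omega$ be \eqref{eq:law} conditioned on the boundary being open with $\tau=\pm1$. Inside an open circuit $\Gamma$, and given everything outside it, the law is $\P_\Gamma^\pm$. We call this the \emph{Markov property}.

From now on we treat both boundary conditions together. We let $(\tau,\w,\sigma,\tilde\sigma)$ denote either of the two systems, and $N$ the current complementary to $\w$. A \emph{face} of an $N$-cluster $A$ is a component of its complement. In a face, the closed edges incident to $A$, taken in cyclic order, are dual to the edges of a closed $\w$-open walk. We call this walk the \emph{rim} of the face. Both $\tau$ and $H_\de$ are constant on it.

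\section{Properties of the representation}\label{sec:prop}

\subsection{Correlation inequalities and RSW theory}

Let $\w^\pm=\w\cap\xi^\pm(\tau)$. We order configurations by $\zeta=(\tau,\w^+,-\w^-)$. The following monotonicity is essentially that of \cite{GL} and \cite[Section 3.1]{AHL}.

\begin{lemma}\label{lem:FKG}
Consider \eqref{eq:law} on a finite graph. Let $V$ be a set of vertices and $F$ a set of edges with endpoints in $V$. Given $(\tau_V,\w_F)$, the law of $\zeta$ is positively associated, and it is stochastically increasing in the restriction of $\zeta$ to $(V,F)$.
\end{lemma}

\begin{proof}
On any finite multigraph, $\tau$ has weight $W(\xi^+(\tau))W(\xi^-(\tau))$, where $W(E')$ is the average of $\prod_{uv\in E'}(\cc+\sigma_u\sigma_v)$ over uniform spins. The ratio $W(E'\cup\{uv\})/W(E')$ equals $\cc$ plus a two-point function of a ferromagnetic Ising model on $E'$. By the Griffiths inequalities, $W$ is increasing and log-supermodular. We have
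\[
\xi^+(\tau\vee\tau')\supset\xi^+(\tau)\cup\xi^+(\tau'),\qquad\xi^+(\tau\wedge\tau')=\xi^+(\tau)\cap\xi^+(\tau'),
\]
and symmetrically for $\xi^-$. Hence $\tau$ satisfies the FKG lattice condition. Given $\tau$, the sets $\w^\pm$ are independent FK-Ising models on $\xi^\pm(\tau)$, and they increase with these edge sets. This proves the lemma when $F$ is empty.

Conditioning on $\w_F$ contracts the open edges of $F$ and deletes the closed ones, so association holds in general. One passes from a lower condition to a higher one by three kinds of moves. First close edges of $\w^-_F$. Then raise spins at vertices with no open edge of $F$. Finally open edges between $+$ vertices. The second move was treated above. Opening $uv$ multiplies the weights by a constant times $2^{\mathbf 1\{u\leftrightarrow v\}}$, where the connection uses the other edges. So the first and third moves reweight by increasing functions of $\zeta$.
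\end{proof}

In particular, whatever the configuration outside a polygon $\Omega$, the law inside lies between $\P^-_\Omega$ and $\P^+_\Omega$. For a vertex $x$ we write $B_r(x)=x+r\DD_{\de/r}$, and $B_r=B_r(0)$.

\begin{lemma}[Existence of circuits]\label{lem:RSW}
Fix a sign $s$.
\begin{enumerate}[(i)]
\item Let $K$ be compact and connected, and let $\rho>0$. Condition on any configuration outside the $\rho$-neighbourhood of $K$. For small $\de/\rho$, with probability at least $c>0$, this neighbourhood contains an $\w^s$-circuit surrounding $K$. The constant depends only on the shape of $K/\rho$.
\item There are $C,\alpha>0$ such that, for $\de\le r\le R$ and any configuration outside $B_R\setminus B_r$, this annulus has no $\w^s$-circuit around $B_r$ with probability at most $C(r/R)^\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in $\DD_\de$. Almost surely no barrier contains $0$. By Theorem \ref{thm:currents} there are $r'<r$ such that, for small $\de$, the following holds with probability at least $1/2$. The boundary cluster of $\n$ avoids $B_{2r}$, and no cluster of $\n^\dagger$ crosses $B_r\setminus B_{r'}$. On this event the annulus contains an $\w$-circuit.

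Flip $\tau$ on all non-boundary clusters of $\n$. This preserves the law of $(\n,\tau,\tau^\dagger)$. When the boundary cluster avoids $B_{2r}$, it also preserves the conditional law of $\w$ in $B_r$. Hence an $\w^-$-circuit surrounds $B_{r'}$ with $\P^+_{\DD_\de}$-probability at least $1/4$.

By symmetry and Lemma \ref{lem:FKG}, the same bound holds for either sign, in any disc of radius $\rho\gg\de$, under any conditioning outside that disc. Cover $K$ by boundedly many discs of radius comparable to $r'\rho$ and surround each by a circuit, using positive association. The outer boundary of the union of their interiors is the circuit required in (i). For (ii), apply (i) to circles on successive dyadic scales.
\end{proof}

\subsection{Replacing a spin by a circuit}

Let $\C^\eps(x)$ be the cluster of the outermost open circuit that surrounds $x$ within $B_\eps(x)$. If there is no such circuit, or if $\eps=0$, let it be the cluster of $x$. Let $\sigma^\eps(x)$ and $\tilde\sigma^\eps(x)$ be the spins of this cluster.

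Let $E^\eps$ be the event that $\C^\eps(0)$ is the boundary cluster. It is increasing in $\w^+$, and $E^0\subset E^\eps$. Put
\[
q_\Omega(\eps)=\P^+_\Omega(E^\eps)=\langle\sigma^\eps(0)\rangle^+_\Omega,\qquad q(\eps)=q_{\DD_\de}(\eps),\qquad a(r)=q_{B_r}(0)=a_{\de/r}.
\]
The function $a$ is decreasing, and $q(0)=a(1)=a_\de$.

\begin{lemma}[Ratio estimate]\label{lem:ratio}
One has $a(2r)\geq c\,a(r)$. If $\de\ll\eps\le r/4$ and $\Omega_1,\Omega_2\supset B_r$, then
\begin{equation}\label{eq:quasi}
a(\eps)\le\frac{q_{\Omega_i}(0)}{q_{\Omega_i}(\eps)}\le Ca(\eps),\qquad
\frac{q_{\Omega_1}(0)}{q_{\Omega_1}(\eps)}=\big(1+O((\eps/r)^\alpha)\big)\frac{q_{\Omega_2}(0)}{q_{\Omega_2}(\eps)}.
\end{equation}
\end{lemma}

\begin{proof}
The ratio in question is $\P^+_\Omega(E^0\mid E^\eps)$. The Markov property at the outermost circuit in $B_\eps$, together with monotonicity, shows that it is at least $a(\eps)$. In particular $a(2r)\geq q_{B_{2r}}(r)\,a(r)$. The first factor is bounded below: compare with a larger domain and apply Lemma \ref{lem:RSW}(i) to a circle and a segment.

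Let $\mathsf R$ be the event that $\partial\Omega$ is $\w^+$-connected to $\partial B_{\eps/2}$. Under any conditioning outside $B_{2\eps}$, monotonicity gives $\P(E^0)\le\P(\mathsf R)\,a(\eps/2)$. Association and Lemma \ref{lem:RSW} give $\P(E^\eps)\geq c\,\P(\mathsf R)$. Therefore
\begin{equation}\label{eq:upper}
\P^+_\Omega(E^0\mid E^\eps,\ \text{any configuration outside }B_{2\eps})\le Ca(\eps).
\end{equation}

For the last claim we use the coupling of Hillairet, as adapted in \cite[Section 3.3]{AHL}. We couple $\zeta_i\sim\P^+_{\Omega_i}(\cdot\mid E^\eps)$, $i=1,2$, with $\zeta_0\sim\P^-_{B_r}$. First sample $\zeta_1,\zeta_2$ outside $B_r$. Then reveal edges of $B_r\setminus B_{2\eps}$ one at a time, each after the spins at its endpoints, using the same uniform variables for all three configurations. Since $E^\eps$ is increasing, Lemma \ref{lem:FKG} keeps $\zeta_1,\zeta_2\geq\zeta_0$ at every stage.

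We reveal only edges bordering a face that can be reached from outside $B_r$ by crossing revealed edges not in $\w_0^+$. This uncovers the outermost $\w_0^+$-circuit $\Gamma$ of the annulus, if there is one, and nothing inside it. In that case $\zeta_1$ and $\zeta_2$ have the same conditional law $\P^+_\Gamma(\cdot\mid E^\eps)$ inside $\Gamma$. The opposite case has probability at most $C(\eps/r)^\alpha$, and there we use \eqref{eq:upper}. So the two ratios differ by at most $C(\eps/r)^\alpha a(\eps)$, and both are at least $a(\eps)$.
\end{proof}

\begin{prop}\label{prop:replace}
For each $j$, let $s_j$ be $\sigma$ or $\tilde\sigma$, and let $\eps_j\in\{0,\eps\}$. Uniformly over points $x_1,\dots,x_n$ at distance at least $d>0$ from each other and from $\partial D$,
\[
\lim_{\eps\to0}\limsup_{\de\to0}\Big|\E\prod_j\frac{s_j^{\eps_j}(x_j)}{q(\eps_j)}-\E\prod_j\frac{s_j(x_j)}{a_\de}\Big|=0.
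\]
\end{prop}

\begin{proof}
Let $\rho=d/4$ and $4\eps<r<\rho$. Let $\mathsf A_j$ be the event that $\C^{\eps_j}(x_j)$ reaches $\partial B_\rho(x_j)$. Let $\mathsf B_j$ be the event that no open circuit in $B_\rho(x_j)$ surrounds $B_r(x_j)$. Split $\mathsf A_j$ according to the value $s$ of $\tau$ on the cluster. Each part is increasing in $\w^s$, whereas the absence of an $\w^s$-circuit is decreasing. Given the configuration outside $B_\rho(x_j)$, Lemmas \ref{lem:FKG} and \ref{lem:RSW} therefore give
\begin{equation}\label{eq:arm}
\P(\mathsf A_j)\le2q_{B_\rho}(\eps_j),\qquad\P(\mathsf A_j\cap\mathsf B_j)\le C(r/\rho)^\alpha q_{B_\rho}(\eps_j).
\end{equation}
By \eqref{eq:quasi}, $q_{B_\rho}(\eps_j)/q(\eps_j)\le Ca(\rho)/a(1)$, which is bounded for fixed $\rho$. If some $\mathsf A_j$ fails, averaging over the sign of that cluster gives zero. So $\bigcup_j\mathsf B_j$ contributes $O_d(r^\alpha)$ to each expectation.

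Otherwise, condition on the outermost open circuits $\Gamma_j$ around $x_j$ in $B_\rho(x_j)$, and on everything outside them. The conditional expectation is $\prod_js_j(\Gamma_j)\,q_{\Gamma_j}(\eps_j)/q(\eps_j)$, where $q_{\Gamma_j}$ is centred at $x_j$. By \eqref{eq:quasi},
\[
\frac{q_{\Gamma_j}(\eps)}{q(\eps)}=\big(1+O((\eps/r)^\alpha)\big)\frac{q_{\Gamma_j}(0)}{a_\de},\qquad\frac{q_{\Gamma_j}(0)}{a_\de}\le\frac{a(r)}{a(1)}\le C_r.
\]
Let $\de\to0$, then $\eps\to0$, then $r\to0$.
\end{proof}

\section{Convergence of the magnetisation field}\label{sec:conv}

We work in a coupling where the convergence of Theorem \ref{thm:currents} is almost sure. The barriers of one iteration are pairwise disjoint, because $\CLE_4$ loops touch neither each other nor the boundary of their domain.

\subsection{Identification of the clusters}

The matching in Theorem \ref{thm:currents} is not required to be one-to-one. We first show that it is.

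\begin{lemma}\label{lem:close}
For each $\rho>0$, the probability that two distinct $N$-clusters of diameter at least $\rho$ come within distance $\eta$ of each other tends to $0$ as $\de\to0$ and then $\eta\to0$.
\end{lemma}

\begin{proof}
The barriers are disjoint and locally finite. So the claim holds if we also require the two clusters to be at Hausdorff distance at least some fixed $r>0$. It remains to exclude two clusters that both approximate one barrier $A$.

We can choose, from a countable family, balls $B'$ and $B(z,r)$ that meet $A$ and have the following properties. We have $B(z,5r)\subset D$; the ball $B'$ has radius at most $r$ and is at distance at least $10r$ from $z$; and $\bar B'$ meets no other barrier of diameter at least $r/2$. Fix such balls. Reveal in a fixed order the $N$-clusters meeting $B'$, together with their rims and the spins there. Stop at the first cluster $A_1$ of diameter at least $r$. It approximates $A$.

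A second approximation of $A$ would contain an $N$-path in $B(z,2r)$, of diameter at least $r/2$, disjoint from $A_1$ and within distance $o(1)$ of it. Reveal the configuration in $B(z,2r)$ and suppose that such a path exists. It lies in a face $\Omega$ of $A_1$, whose rim has some sign $s$. Replacing everything outside $\Omega$ by $\w^s$-open edges does not change the conditional law in $\Omega$. By Lemmas \ref{lem:FKG} and \ref{lem:RSW}, with conditional probability at least $c$, no $N$-path in $\Omega$ crosses $B(z,4r)\setminus B(z,3r)$. The cluster of our path is then at distance $o(1)$ from $A_1$, but at Hausdorff distance at least $r$ from it. By the first paragraph this has vanishing probability. Hence so does the existence of the path.
\end{proof}

Thus each barrier $A$ is approximated by a unique cluster $A^\de$, with probability tending to one.

\begin{lemma}[No gaps]\label{lem:sep}
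Fix $x,y\in D$. For each barrier $A$, with probability tending to one, $A^\de$ separates $x$ from $y$ if and only if $A$ does.
\end{lemma}

\begin{proof}
Almost surely $x,y\notin A$. If $A$ does not separate them, a path joins them at positive distance from $A$, and the claim is clear. Suppose that $A$ separates them but $A^\de$ does not. Let $\Omega$ be the face of $A^\de$ containing both.

Some lattice circuit within distance $o(1)$ of $A^\de$ separates $x$ from $y$. Join each of its vertices to $A^\de$ by a short path. This writes the circuit, modulo $2$, as a sum of closed walks, each formed by a short path and a path in $A^\de$. One of these separates $x$ from $y$. Cutting its short path at the visits to $A^\de$, we find a lattice crosscut $\varsigma$ of $\Omega$, of diameter $o(1)$, that separates $x$ from $y$ in $\Omega$.

Fix two simple polygonal arcs from $x$ to $y$ in $D$ that meet only at their ends. The crosscut stays away from $x$ and $y$. So for small $\rho$ it lies in a ball $B(z,\rho)$ from a fixed finite family, with $z$ at distance at least $10\rho$ from one of the two arcs, say $\beta$. The end edges of $\varsigma$ divide the rim of $\Omega$ into two pieces. Each piece, together with $\varsigma$, bounds a region containing exactly one of $x,y$, and so comes within $O(\de)$ of $\beta$. Following the rim from one piece into the other, we see that for one of the signs $s$ the following event occurs.

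\smallskip\noindent$\mathsf P$: there is a path $\varsigma\subset B(z,\rho)$ in the lattice of $N$, of diameter at most $\eta$, whose endpoints are $N$-connected to $\partial B(z,2\rho)$. Moreover some $\w^s$-open walk, with both ends within distance $\rho$ of $\beta$, crosses $\varsigma$ an odd number of times.

\smallskip Given the configuration in $B(z,2\rho)$, the event $\mathsf P$ is increasing in $\w^s$. Consider the event that an $\w^s$-circuit in the $2\rho$-neighbourhood of $\beta$ surrounds its $\rho$-neighbourhood. By Lemmas \ref{lem:FKG} and \ref{lem:RSW}, both events occur with probability at least $c\,\P(\mathsf P)$. In that case one excursion of the walk outside the circuit crosses $\varsigma$ an odd number of times. Close this excursion along the circuit. The result is a closed open walk that separates the endpoints of $\varsigma$. These endpoints therefore lie in distinct $N$-clusters of diameter at least $\rho$. Lemma \ref{lem:close} shows that $\P(\mathsf P)\to0$ as $\de\to0$ and then $\eta\to0$.
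\end{proof}

It follows that the holes of $A$ correspond to distinct faces of $A^\de$. Taking $y$ near $\partial D$, it also follows that the $k$-th $N$-cluster surrounding a fixed point approximates the $k$-th barrier surrounding it. Here the boundary cluster of $\n$ is considered to surround every point.

\begin{lemma}[Heights]\label{lem:label}
Let $O$ be the hole containing $x$ of the $k$-th barrier $A$ around $x$. Let $Lm_O$ be the boundary value of $h$ in $O$, and $m^\de$ the value of $H_\de$ on the rim of the corresponding face. Then $\P(m^\de=m_O)\to1$.
\end{lemma}

\begin{proof}
Flip the signs carried by all $N$-clusters inside this face. This preserves the law of $(H_\de,N)$. It replaces $H_\de$ by $2m^\de-H_\de$ in the face and changes nothing elsewhere. As $|m^\de|\le k$, we may pass to a joint subsequential limit $(h,h',m)$ of the two heights and $m^\de$. Both $h$ and $h'$ are GFFs with the same barriers. We have $h'=2Lm-h$ in $O$, and $h'=h$ in the other holes of $A$ by Lemma \ref{lem:sep}.

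The boundary value in a hole is determined by the field in that hole. The holes of $A$ take two boundary values, which differ by $L$, and each is taken infinitely often. So the other holes determine this pair of values. The pair must contain both $Lm_O$ and $L(2m-m_O)$. Since $m-m_O$ is an integer, $m=m_O$.
\end{proof}

Match the boundary carpet with the boundary cluster of $\w$. Match the carpet in a hole of a barrier with the $\w$-cluster containing the rim of the corresponding face. Any finite set of carpets is matched injectively, with probability tending to one. We give matched clusters the same sign, and the remaining clusters independent signs.

The outer rim of the $(k+1)$-st $N$-cluster around $x$ belongs to the same $\w$-cluster as the rim around $x$ of the $k$-th, since no $N$-cluster separates them. Up to $O(\de)$, the cluster $\C^\eps(x)$ is therefore determined by the first $N$-cluster around $x$ that is contained in $B_\eps(x)$. The three lemmas now give, for $x^\de\to x$,
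\begin{equation}\label{eq:epsconv}
\P\big[(\sigma^\eps,\tilde\sigma^\eps)(x^\de)=(\sigma^\eps,\tilde\sigma^\eps)(x)\big]\longrightarrow1,
\end{equation}
where the right-hand variables are those of Theorem \ref{thm:cont}. This requires that no loop around $x$ has maximal distance exactly $\eps$ from $x$. That holds almost surely for all but countably many $\eps$, both for a fixed $x$ and for almost every $x$. In particular $q(\eps)\to p(\eps)$ for such $\eps$. The continuum quantities below are right-continuous in $\eps$, so the exceptional values do not affect their limits as $\eps\to0$.

Combining \eqref{eq:epsconv} with Proposition \ref{prop:replace}, both of the following limits exist and
\begin{equation}\label{eq:link}
\lim_{\de\to0}a_\de^{-n}\,\E\prod_js_j(x_j^\de)=\lim_{\eps\to0}p(\eps)^{-n}\,\E\prod_js_j^\eps(x_j).
\end{equation}
For $n=1$ and $+$ boundary conditions, the right-hand side involves only the boundary carpet, and so does not depend on $g$. By Theorem \ref{thm:CHI} it equals $\CR(x,D)^{-1/8}$. Taking $D=B(0,r)$ gives
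\begin{equation}\label{eq:regvar}
\lim_{\de\to0}\frac{a_{\de/r}}{a_\de}=\lim_{\eps\to0}\frac{p(\eps/r)}{p(\eps)}=r^{-1/8}.
\end{equation}

\subsection{Couplings and joint convergence}

\begin{proof}[Proof of Theorem \ref{thm:field}]
The statement about $a_\de$ is \eqref{eq:regvar}. Write $\Phi^\eps_\de=\sigma^\eps/q(\eps)$ and $\Phi_\de=\Phi_\de^0$. Let $\mu^\eps_{\C,\de}$ be the measure $q(\eps)^{-1}\mathbf 1\{\C^\eps(x)=\C\}\,dx$, so that $\Phi^\eps_\de$ is the signed sum of these measures. Define $\Phi^\eps$ and $\mu_\C^\eps$ in the continuum in the same way, using $p(\eps)$.

\smallskip\noindent\textbf{Step 1. A two-point bound.} Potter's bound and \eqref{eq:regvar} give $a(r)/a(1)\le C_\eta r^{-1/8-\eta}$ for $\de\le r\le1$ and any $\eta>0$. For $x,y$ in a compact subset of $D$, and for $\eps=0$ or $\eps\gg\de$, we claim that
\begin{equation}\label{eq:two}
0\le\E[\Phi_\de^\eps(x)\Phi_\de^\eps(y)]\le C\max(|x-y|,\eps,\de)^{-1/4-2\eta}.
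\end{equation}
If $|x-y|$ is large compared to $\eps$ and $\de$, use \eqref{eq:arm} and \eqref{eq:quasi} in two disjoint balls of radius comparable to $|x-y|$. Otherwise bound the expectation by $q(\eps)^{-2}$ and use \eqref{eq:quasi}.

\smallskip\noindent\textbf{Step 2. Approximation in $L^2$.} Let $f\in C_c(D)$. As the signs are independent,
\begin{equation}\label{eq:L2}
\E\big[(\Phi_\de(f)-\Phi^\eps_\de(f))^2\big]=\E\sum_\C\big(\mu^0_{\C,\de}(f)-\mu^\eps_{\C,\de}(f)\big)^2 .
\end{equation}
Expand this as a double integral. The region $|x-y|\geq d$ contributes $o(1)$ as $\de\to0$ and then $\eps\to0$, by Proposition \ref{prop:replace}. The region $|x-y|<d$ contributes at most
\[
C\sum_Q\E\sum_\C\big(\mu^0_{\C,\de}(Q)^2+\mu^\eps_{\C,\de}(Q)^2\big),
\]
where $Q$ runs over $O(d^{-2})$ squares of side $3d$. By \eqref{eq:two} this is $O(d^{3/2})$. So \eqref{eq:L2} tends to $0$.

For fixed $\eps$, \eqref{eq:epsconv} and bounded convergence give $\Phi^\eps_\de(f)\to\Phi^\eps(f)$ in $L^2$. Hence $\Phi^\eps(f)$ is Cauchy in $L^2$ as $\eps\to0$. By orthogonality, the family $(\mu^\eps_\C(f))_\C$ converges in $L^2(\P;\ell^2)$, and its limit defines measures $\mu_\C$. It follows that $\Phi_\de(f)$ converges in $L^2$ to the signed sum of the $\mu_\C(f)$. The same argument applies to $\tilde\sigma$, since the products of signs and labels are again independent fair signs. All four limits take place in one coupling, so the convergence is joint.

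\smallskip\noindent\textbf{Step 3. Topology.} For $-1<s<0$, the kernel of the $H^s$ norm is $O(|x-y|^{-2-2s})$. So for $s<-1/8$ and $\chi\in C_c^\infty(D)$, the bound \eqref{eq:two} shows that $\E\|\chi\Phi_\de\|^2_{H^s}$ is bounded. By Rellich's theorem the fields are tight in $H^s_{\rm loc}$ for every $s<-1/8$. By Fatou's lemma, $\sum_\C\E\|\chi\mu_\C\|^2_{H^s}<\infty$. Given $h$, the terms of each series are independent and symmetric. The series therefore converge almost surely and in $L^2$.

\smallskip\noindent\textbf{Step 4. Identification of the measures.} Let $\C$ be the carpet in a hole $O$. By \eqref{eq:two}, $\mu_\C$ has locally finite $\beta$-energy for $\beta<7/4$. So it gives no mass to $\partial O\cap D$, which consists of pieces of level lines and has dimension at most $3/2$. On compact subsets of $O$, it is the limit of
\[
p(\eps)^{-1}\mathbf 1\{\text{the loop of $\C$ around $x$ lies in }\bar B(x,\eps)\}\,dx .
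\]
This is a function of a $\CLE_4$ in the Jordan domain $O$, and the function does not depend on $g$. We may thus evaluate it on the boundary carpet at $U=0$. There, Step 2 shows that it is the limit of the rescaled counting measure of the boundary cluster. That limit is identified with a multiple of the box-counting measure in \cite[Sections 4--5]{AHL}. Its mean is $\CR(z,O)^{-1/8}dz$ by \eqref{eq:link}.
\end{proof}

\section{The correlation functions}\label{sec:corr}

In this section $g>1$ is arbitrary, so that $L>2\lambda$. We fix $D$ and $X$, and constants may depend on both. All domains are simply connected subsets of $D$.

\subsection{An exploration that separates the points}

We need two facts about a GFF with constant boundary value $v$ in a domain with two marked prime ends $a,b$.

\begin{enumerate}[(L1)]
\item \cite{ASW,AS} Suppose that $|v-m|<\lambda$. The level line of height $m$ from $a$ to $b$ is a simple $\SLE_4(\rho,-2-\rho)$ curve with $-2<\rho<0$. It has values $m\pm\lambda$ on its two sides, and it touches both boundary arcs. Each complementary component has value $v$ on one arc and value $m+\lambda$ or $m-\lambda$ on the other. In each component draw the level line of height $m$ between the ends of these arcs, which touches only the first arc, and repeat. This builds the two-valued set with values $m\pm\lambda$. The hole around a fixed point is found after finitely many curves. Two-valued sets with a larger range are obtained by continuing in the holes.
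\item \cite[Proposition 5.3]{MSW}, see also \cite[Section 1.2]{Leh}. Suppose that $v=0$. The level line of height $0$ from $a$ to $b$ enters no loop of $\A_{-2\lambda,2\lambda}$. Follow it, and trace each loop that it touches at the first contact. The result is a continuous curve, the symmetric $\SLE_4(-2)$, whose initial segments are local sets. The boundary values are $\pm2\lambda$ on the inner sides of the loops and $0$ elsewhere. While a loop is being traced, nothing is disconnected from $b$ until the loop closes.
\end{enumerate}
Each of these curves generates a chordal Loewner chain $(\mathfrak g_t,W_t)$, with remaining domain $O_t$. Let $v_t$ be the conditional mean of the field, and $P_t=-2\Im(\mathfrak g_t-W_t)^{-1}$. For a Brownian motion $B$,
\begin{equation}\label{eq:loewner}
dv_t(z)=P_t(z)\,dB_t,\qquad\partial_tG_{O_t}(z,w)=-P_t(z)P_t(w),\qquad\partial_t\log\CR(z,O_t)=-P_t(z)^2.
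\end{equation}

Consider a domain $O$ at height $v$, with $Y=X\cap O$ containing at least two points. Take two points of $Y$ at maximal hyperbolic distance, and let $a,b$ be the ends of their perpendicular bisector. We define a \emph{step} as follows.
\begin{itemize}
\item \emph{Barrier step}, if $kL<v<(k+1)L$. Let $m$ be the point of $[kL+\lambda,(k+1)L-\lambda]$ closest to $v$, and sample the two-valued set of (L1).
\item \emph{Carpet step}, if $v\in L\Z$. Run the curve of (L2), for the field minus $v$, until a point of $Y$ is first disconnected from $b$.
\end{itemize}
After a step, each component meeting $Y$ is again at a constant height, and the iteration of the introduction continues there by the same rule. Only finitely many heights modulo $L$ can occur. The \emph{exploration} starts from $(D,u)$ and performs steps in every component with at least two points of $X$.

\begin{lemma}\label{lem:moment}
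Let $O'(x)$ be the component containing $x$ after one step. For every $\beta<1/2$,
\[
\E\prod_{x\in Y}\CR(x,O'(x))^{-\beta}\le C\prod_{x\in Y}\CR(x,O)^{-\beta}.
\]
\end{lemma}

\begin{proof}
Write $\beta=\alpha^2/2$ with $0<\alpha<1$. Along the curves of (L1), the function $\cos(\alpha(v_t-m))$ is bounded below. By \eqref{eq:loewner}, each factor $\CR_t(x)^{-\beta}\cos(\alpha(v_t(x)-m))$ is a local martingale, as in \cite{SSV}. Their product has relative drift at most $C\sum_{x\neq y}P_t(x)P_t(y)$, the sum being over points of the current domain. Multiplying the product by $\exp(C\sum_{x\neq y}G_t(x,y))$ therefore gives a positive supermartingale. Since $0\le G_t\le G_D$, this proves the bound for the set in (L1).

For a carpet step, take $v=0$. Sample $\A_{-\lambda,\lambda}$, and then $\A_{-\lambda,\lambda}$ again in each of its holes. The resulting set contains the level line of (L2). A loop of $\A_{-2\lambda,2\lambda}$ that is not part of this set lies compactly in one of its holes, and so does not touch the level line. The curve of (L2) is thus contained in the set, and we apply the first bound twice.
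\end{proof}

\begin{lemma}\label{lem:terminate}
Start from $(O,v,Y)$. Let $\mathsf K$ be the first step that splits $Y$, and let $V_k$ be the product over $x\in Y$ of the conformal radii after $k$ steps, raised to the power $-1/4$. Then $\E\sum_{k\le\mathsf K}V_k\le CV_0$. Consequently the exploration ends almost surely, with each $x_j$ alone in a domain $O_j$, and
\begin{equation}\label{eq:final}
\E\prod_j\CR(x_j,O_j)^{-1/4}<\infty.
\end{equation}
\end{lemma}

\begin{proof}
The hyperbolic diameter $d_k$ of $Y$ in the current domain increases with $k$, and it is at least the diameter in $D$. A step splits $Y$ whenever the level line from $a$ to $b$ separates the two chosen points. Map $(a,b)$ to $(0,\infty)$ in $\HH$, so that these points become $e^{i\theta}$ and $-e^{-i\theta}$, with $\theta$ bounded away from $\pi/2$.

The probability of separation is bounded below. Indeed, with positive probability the curve stays close to the imaginary axis up to $2i$ and then goes round to hit $(-\infty,-2)$ \cite{MW}. The probability tends to $1$ as $d_k\to\infty$, since then $\theta\to0$ and the curve almost surely avoids $\pm1$.

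By H\"older's inequality and Lemma \ref{lem:moment} with $\beta=1/3$, there is $d_*$ such that
\[
\E[V_{k+1};\,\mathsf K>k+1\mid\text{first $k$ steps}]\le V_k/2\qquad\text{on }\{\mathsf K>k,\ d_k\geq d_*\}.
\]
The number of steps with $d_k<d_*$ has a geometric tail. During those steps $V_k\le C\le C'V_0$, by Koebe's growth theorem. Finally, any single step multiplies the expectation by at most $C$. This proves the first claim. The rest follows by induction on $|Y|$, since different components are conditionally independent.
\end{proof}

\subsection{The twisted partition function}

Let $Y\subset O$ be finite and non-empty. Let $\hat O$ be the double cover of $O$ branched over $Y$, with deck transformation $\iota$. Let $\T=\R/2L\Z$, and write $|\cdot|:\T\to[0,L]$ for the distance to $0$.

A \emph{twisted map} is a locally Lipschitz map $\phi:\hat O\to\T$ with $\phi\circ\iota=-\phi$. Both $|\phi|$ and $|\nabla\phi|$ descend to $O$, and all integrals below are over $O$. At a point of $Y$, $\phi$ equals $0$ or $L$. We call the \emph{label} of that point $+1$ or $-1$ accordingly.

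A \emph{sector} is a homotopy class of compactly supported twisted maps. Two such maps are in the same sector exactly when their difference lifts to a compactly supported odd real function. The labels depend only on the sector. Suppose that $O'\subset O$ is a disjoint union of domains, each meeting $Y$, which together cover $Y$. A choice of one sector in each component extends by zero to a sector of $O$, which we say \emph{comes from} $O'$.

\begin{lemma}\label{lem:top}
This extension is injective. It is bijective if $O'$ is connected. Suppose that $O'$ has two components, and that $J$ is a Jordan curve in one of them which surrounds all its points of $Y$. If their number is even, then every sector with zero winding along the lifts of $J$ comes from $O'$.
\end{lemma}

\begin{proof}
Choose a closed Jordan disc in each component, containing its points of $Y$ and the supports under consideration. Let $\hat K$ be the preimage in $\hat O$ of the complement of these discs. Every component of $\hat K$ reaches $\partial\hat O$. So a compactly supported real function that takes values in $2L\Z$ on $\hat K$ vanishes there. This gives injectivity.

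In the other two cases, each component of $\hat K$ is planar and has a single end at $\partial\hat O$. Its homology is generated by that end and, in the second case, the lifts of $J$. A representative of the sector therefore has a unique real lift on $\hat K$ that vanishes near $\partial\hat O$. This lift is odd by uniqueness. Subtracting an odd extension of it gives a representative supported in $O'$.
\end{proof}

Let $v:O\to[0,L]$ be harmonic. If $|Y|$ is odd, assume that $v$ vanishes on a boundary arc around a prime end $b$. A \emph{cut} is a family of disjoint arcs pairing the points of $Y$, with one point joined to $b$ if $|Y|$ is odd. Off a cut the cover is trivial, and we choose a sheet. Let $\chi$ be a smooth cutoff equal to $1$ near the cut, and vanishing near $\partial O$ except, in the odd case, close to $b$. Let $\phi_0$ be the odd real function equal to $(1-\chi)v$ on the chosen sheet. The \emph{excess energy} of a sector $\s$ is
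\[
\En(O,v,\s)=\inf_{\psi\in\s}\int\big(|\nabla(\phi_0+\psi)|^2-|\nabla v|^2\big).
\]
It depends on these choices only through the sheet near the boundary. Changing that sheet replaces $\s$ by $-\s$, which has the same labels. We use the same definition when $v$ takes values in $[-L,0]$, with $|v|$ in place of $v$ in the next formula.

Let $\phi=\phi_0+\psi$. The function $w=|\phi|-v$ vanishes on the boundary, and $v$ is harmonic. Hence
\begin{equation}\label{eq:fold}
\int\big(|\nabla\phi|^2-|\nabla v|^2\big)=\int|\nabla w|^2 ,
\end{equation}
and in particular $\En\geq0$.

For a Brownian loop $\ell$, let $\mathsf w(\ell)$ be the number of points of $Y$ around which $\ell$ winds an odd number of times. With $\mu^{\rm loop}_O$ the Brownian loop measure \cite{LW}, set
\begin{equation}\label{eq:Z}
Z_O(Y)=\prod_{x\in Y}\CR(x,O)^{-1/8}\exp\Big(2\int\lfloor\mathsf w/2\rfloor\,d\mu_O^{\rm loop}\Big),\qquad M(O,v,\s)=Z_O(Y)\,e^{-\En(O,v,\s)/4\pi}.
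\end{equation}
Thus $Z$ is a renormalised version of $\exp(-\mu^{\rm loop}_O\{\mathsf w\text{ odd}\})$, the winding field correlation studied in \cite{BCL,AL}. Only loops of diameter at least $\min_{i\neq j}|x_i-x_j|$ contribute to the integral. So
\begin{equation}\label{eq:Mbound}
0\le M(O,v,\s)\le C\prod_{x\in Y}\CR(x,O)^{-1/8}.
\end{equation}

Now fix labels $t=(t_x)_{x\in X}$. For a constant $v\in[0,L]$, let $F(O,v,Y)$ be the sum of $M(O,v,\s)$ over the sectors with these labels. Extend $F$ to real $v$ by requiring that it be even in $v$, and that adding $L$ to $v$ have the effect of flipping all labels. For odd $|Y|$ this defines $F$ when $v\in L\Z$, and we set $F=0$ for other $v$. For a single point there is one sector, so $F(O,v,\{x\})$ is $\CR(x,O)^{-1/8}$ if $v\in L\Z$ and $(-1)^{v/L}=t_x$, and $0$ otherwise.

For constant $v$, the minimisers are the harmonic twisted maps with boundary value $v$, one in each sector. Map $O$ to $\HH$ and reflect across $\R$. The differential of such a map becomes the imaginary part of a holomorphic form on the curve of \eqref{eq:theta}, which is real along $\R$. So the map is
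\begin{equation}\label{eq:harm}
\phi=v+L\,\Im\int\frac{R(z)\,dz}y,\qquad\text{with}\qquad\frac{\En}{4\pi}=\frac{\pi g}4\int_\HH\frac{|R|^2}{|y|^2},
\end{equation}
where $R$ is a real polynomial of degree at most $|Y|-2$. Conversely, \eqref{eq:harm} defines a twisted map exactly when its value at each branch point, along every path, lies in $L\Z$.

The sum of $e^{-\En/4\pi}$ over all sectors is thus a Gaussian sum over a translate of a lattice. By Poisson summation it is largest at $v=0$. At $v=0$ it is at most the corresponding sum in $D$, since extension by zero preserves energy. Therefore
\begin{equation}\label{eq:Fbound}
0\le F(O,v,Y)\le C\prod_{x\in Y}\CR(x,O)^{-1/8}.
\end{equation}

\subsection{The martingale}

By the symmetries of $F$, we may assume that barrier steps take place in $[0,L]$ and that carpet steps start at height $0$. Consider one of the curves $\gamma$ used in a step, in a domain $O$ containing $Y$. In a barrier step we assume that $|Y|$ is even. Let $T$ be the first time a point of $Y$ is disconnected from the target $b$, or the terminal time of $\gamma$ if this never happens. For $t<T$, Lemma \ref{lem:top} identifies the sectors of $O_t$ with those of $O$. Put $M_t=M(O_t,v_t,\s)$.

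\begin{lemma}\label{lem:ito}
For each sector $\s$, the process $M_t$ is a local martingale on $[0,T)$.
\end{lemma}

\begin{proof}
Fix a cut, a cutoff $\chi$ and a smooth $\psi\in\s$ that is constant near the branch points. We work until $\gamma$ reaches a fixed connected closed set containing the supports of $\chi$ and $\psi$. Countably many such choices exhaust $[0,T)$.

Let $\phi_t=(1-\chi)v_t+\psi$ and $f_t=-\Delta\phi_t/2\pi$. Let $G_t^Y$ be the Green function of $\hat O_t$ acting on odd functions. Minimising over odd real perturbations gives
\begin{equation}\label{eq:quad}
\En_t=\int\big(|\nabla\phi_t|^2-|\nabla v_t|^2\big)-2\pi\langle f_t,G_t^Yf_t\rangle .
\end{equation}
This is a polynomial of degree two in the restriction of $v_t$ to a fixed set.

Let $k_t=-\Delta((1-\chi)P_t)/2\pi$. Then $P_t^Y=(1-\chi)P_t-G_t^Yk_t$ is the odd harmonic function with the same singularity as $P_t$ at the tip. Hadamard's formula on the double cover reads $\partial_tG_t^Y=-P_t^Y\otimes P_t^Y$. Put
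\[
\alpha_t=\langle f_t,P_t^Y\rangle,\qquad\kappa_t=\langle k_t,P_t^Y\rangle.
\]
Integrating by parts, the derivative of \eqref{eq:quad} with respect to $v_t$ in the direction $P_t$ is
\[
4\pi\langle f_t,(1-\chi)P_t\rangle-4\pi\langle f_t,G^Y_tk_t\rangle=4\pi\alpha_t.
\]
The second derivative in this direction is $4\pi\kappa_t$. The variation of $G_t^Y$ contributes $2\pi\alpha_t^2\,dt$. By It\^o's formula and \eqref{eq:loewner},
\begin{equation}\label{eq:dE}
d\En_t/4\pi=\alpha_t\,dB_t+\tfrac12(\alpha_t^2+\kappa_t)\,dt .
\end{equation}

It remains to differentiate $Z$. Work in the coordinate $\mathfrak g_t-W_t$. Near the tip, $P_t-P_t^Y=G_t^Yk_t\sim\kappa_t\Im z$. The function $P_t/2\pi$ is the total mass of Brownian paths from $z$ to the tip, and $(P_t-P_t^Y)/4\pi$ is the mass of those that change sheet. In the normalisation of \cite{LW}, the bubbles at the tip with $\mathsf w$ odd therefore have mass $\kappa_t/4$. By the bubble decomposition \cite{LW}, $O_t$ loses loops with $\mathsf w$ odd at rate $\kappa_t/2$.

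For a single point $x$, written in this coordinate,
\[
P_t^{\{x\}}(z)=-2\Im\frac{\sqrt{(z-x)(z-\bar x)}}{|x|\,z},
\]
which gives $\kappa_t=P_t(x)^2/4$. So loops with odd winding around $x$ are lost at rate $P_t(x)^2/8=\partial_t\log\CR(x,O_t)^{-1/8}$. Since $2\lfloor\mathsf w/2\rfloor=\mathsf w-\mathbf 1\{\mathsf w\text{ odd}\}$, we get $\partial_t\log Z_{O_t}(Y)=\kappa_t/2$. With \eqref{eq:dE}, this gives $d\log M_t=-\alpha_t\,dB_t-\frac12\alpha_t^2\,dt$.
\end{proof}

Let $O_T$ be the union of the components of $O\setminus\gamma[0,T]$ that meet $Y$. Suppose that $\s$ comes from $O_T$, and that $v_T\equiv0$ on each component with an odd number of points. In this case let $M_T$ be the product of the weights $M$ of the components. Otherwise let $M_T=0$.

\begin{lemma}\label{lem:limit}
Almost surely, $M_t\to M_T$ as $t\uparrow T$.
\end{lemma}

\begin{proof}
The limit exists because $M_t$ is a positive local martingale, so we may compute it along any sequence. By monotone convergence in \eqref{eq:Z}, $Z_{O_t}$ tends to the product of the factors $Z$ of the components. So only the energy has to be considered. We map $O$ to a disc, and put $z=\gamma(T)$.

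We first record a length--area estimate. Suppose that $\En_t$ stays bounded along a sequence $t\uparrow T$. Take near-minimisers $\phi_t$, and let $w_t$ be as in \eqref{eq:fold}, extended by zero. These functions have bounded Dirichlet energy. Given $\eta,r_2>0$, there is therefore $r_1>0$ such that each $w_t$ oscillates by at most $\eta$ on some circle $\partial B(z,r)$ with $r\in[r_1,r_2]$. For $t$ close to $T$ we have $\gamma[t,T]\subset B(z,r_1/2)$. The circle then meets $\partial O\cup\gamma[0,t]$, where $w_t$ vanishes. Hence
\begin{equation}\label{eq:circle}
|w_t|\le\eta\quad\text{on }\partial B(z,r).
\end{equation}
We take $r_2$ so small that the disc stays away from $Y$.

\smallskip\noindent\textbf{Case 1. A level line, or the closing of a loop around a point of $Y$.} Here $O_T$ has at most two components. Suppose that $\s$ comes from $O_T$ and that the parity condition holds. Then we can place the cut, $\chi$ and $\psi$ in $O_T$. Formula \eqref{eq:quad} is continuous at $T$, and it converges to the sum of the excess energies of the components. By Lemma \ref{lem:top}, this covers all sectors when $O_T$ is connected, unless it is the interior of a loop with an odd number of points.

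In the remaining situations, $O_T$ has a component $O'$ on which $|v_T|$ is bounded away from $0$ and $L$. For a loop, take its interior, where $|v_T|=2\lambda<L$. Now suppose that a level line splits $Y$. One side has boundary values among $v$ and $m-\lambda$, and the other among $v$ and $m+\lambda$. Here $v\in(0,L)$, and $m\pm\lambda$ cannot both belong to $\{0,L\}$ because $L>2\lambda$. So one of the two sides is a suitable $O'$.

Suppose that $\En_t$ does not tend to infinity, and apply \eqref{eq:circle}. For small $r_2$, one component of $O'\setminus\bar B(z,r)$ contains $Y\cap O'$. It is simply connected, and $|w_t|\le\eta$ on its boundary. So it contains a Jordan curve $J$ around $Y\cap O'$ on which $|w_t|\le2\eta$. By Beurling's estimate, $v_t\to v_T$ uniformly on $O'\setminus B(z,r_1)$. If $\eta$ is small, it follows that $0<|\phi_t|<L$ on $J$.

The sign of $\phi_t$ then distinguishes the two sheets above $J$, so $|Y\cap O'|$ is even. Also $\phi_t$, and hence $\s$, has zero winding along the lifts of $J$. By Lemma \ref{lem:top}, $\s$ comes from $O_T$. The parity condition holds as well: in a barrier step $|Y|$ is even, and in a carpet step $v_T=0$ outside the loop. In all other cases, therefore, $\En_t\to\infty$ and $M_t\to0$.

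\smallskip\noindent\textbf{Case 2. A carpet step that does not end by closing such a loop.} By (L2), $v_T=0$, and $v_t=0$ along a sequence $t\uparrow T$. Along this sequence $\En_t$ is the least energy of a map in $\s$ supported in $O_t$. If $\s$ comes from $O_T$, then $\En_t\le\En_T$.

Conversely, suppose that $\En_t$ is bounded. Then \eqref{eq:circle} says that $|\phi_t|\le\eta$ on the circle. Compose $\phi_t$ with an odd map $\T\to\T$ of degree one that collapses $[-2\eta,2\eta]$ to $0$ and is $(1+O(\eta))$-Lipschitz. The new map vanishes near the circle. Replace it by zero inside the circle, and then on each component of $O\setminus\gamma[0,T]$ that misses $Y$. These regions are simply connected and contain no branch point, so the sector does not change. The resulting map is compactly supported in $O_T$. Hence $\s$ comes from $O_T$, and $\En_T\le(1+O(\eta))\liminf\En_t$. Let $\eta\to0$.
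\end{proof}

\begin{prop}[One step]\label{prop:step}
Let $(O',v')$ run over the components meeting $Y$ after one step from $(O,v)$. Then
\[
F(O,v,Y)=\E\Big[I\prod_{O'}F(O',v',Y\cap O')\Big].
\]
Here $I=1$ for a carpet step. For a barrier step, $I$ is the indicator that every $|Y\cap O'|$ is even.
\end{prop}

\begin{proof}
For a barrier step with $|Y|$ odd, both sides vanish. Otherwise fix a sector. In a carpet step we apply Lemmas \ref{lem:ito} and \ref{lem:limit} once. In a barrier step we apply them successively, in one component at a time, to each piece of level line between two disconnection times. By (L1), finitely many pieces are needed. Throughout, the product of the weights $M$ is bounded by $C\prod_x\CR(x,O'(x))^{-1/8}$, by \eqref{eq:Mbound}. This bound is integrable by Lemma \ref{lem:moment}. So the product is a uniformly integrable martingale.

Now sum over the sectors with the given labels. When the parity conditions hold, Lemma \ref{lem:top} shows that the surviving sectors are in bijection with the choices of one sector in each component. This bijection preserves labels.
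\end{proof}

\subsection{Proof of the formula}

\begin{proof}[Proof of Theorems \ref{thm:corr} and \ref{thm:cont}]
Run the exploration, and let $u_j$ be the height of the final domain $O_j$. Let $\mathcal G$ be the event that
\begin{itemize}
\item $u_j\in L\Z$ and $(-1)^{u_j/L}=t_{x_j}$ for every $j$, and
\item every component created by a barrier step contains an even number of points of $X$.
\end{itemize}
Iterate Proposition \ref{prop:step} until the points are first split. By \eqref{eq:Fbound} and Lemma \ref{lem:terminate}, the contribution of the event that this takes more than $k$ steps tends to $0$ as $k\to\infty$. Induction on the number of points then gives
\begin{equation}\label{eq:rep}
F(D,u,X)=\E\Big[\mathbf 1_{\mathcal G}\prod_j\CR(x_j,O_j)^{-1/8}\Big].
\end{equation}

Let $\mathcal H_\eps$ be the event that each $\C^\eps(x_j)$ has label $t_{x_j}$, and that every carpet other than the boundary carpet equals $\C^\eps(x_j)$ for an even number of indices $j$. Averaging over the signs, the expectation in Theorem \ref{thm:cont} is
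\[
\sum_t\Big(\prod_{j\in S}t_{x_j}\Big)\P(\mathcal H_\eps).
\]

Suppose that $\bar B(x_j,\eps)\subset O_j$. No loop around $x_j$ found so far lies in this ball. A carpet that starts in a hole strictly inside $O_j$ surrounds no other point of $X$. So $\mathcal H_\eps$ forces $u_j\in L\Z$, and it forces the event $\mathcal K_j$ that the loop of $\A_{-2\lambda,2\lambda}(h^{O_j})$ around $x_j$ lies in the ball.

Suppose now that this inclusion holds for every $j$, and that these necessary conditions are met. The number of indices attached to a carpet is the number of points in its domain, minus the numbers in the holes of the barriers that follow it. Working outwards from the innermost holes, the parity condition in $\mathcal H_\eps$ says that every hole of a barrier contains an even number of points. This is equivalent to the second condition in $\mathcal G$. So in this situation $\mathcal H_\eps=\mathcal G\cap\bigcap_j\mathcal K_j$.

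Given the exploration, the events $\mathcal K_j$ are independent. Conformal invariance, Koebe's distortion theorem and \eqref{eq:regvar} give
\[
\frac{\P(\mathcal K_j\mid O_j)}{p(\eps)}\longrightarrow\CR(x_j,O_j)^{-1/8},\qquad\frac{\P(\mathcal K_j\mid O_j)}{p(\eps)}\le C\,\CR(x_j,O_j)^{-1/4},
\]
the second by Potter's bound. If $\bar B(x_j,\eps)\not\subset O_j$, then $\CR(x_j,O_j)\le4\eps$, and $1/p(\eps)$ satisfies the same upper bound. By \eqref{eq:final}, dominated convergence applies. Together with \eqref{eq:rep} it yields
\[
p(\eps)^{-n}\,\P(\mathcal H_\eps)\longrightarrow F(D,u,X).
\]

Sum over $t$ and use \eqref{eq:harm}. The limit in Theorem \ref{thm:cont} is then $Z_D(X)\,\Theta^\bullet_{g,S}(X)$. By \eqref{eq:link}, so is the limit in Theorem \ref{thm:corr}. Finally, $Z_D(X)$ does not depend on $g$. Taking $g=2$, $S=\emptyset$ and $+$ boundary conditions, Theorem \ref{thm:CHI} gives $Z_D(X)\,\Theta^+_{2,\emptyset}(X)=\mathcal I_D(X)$.
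\end{proof}

\end{document}
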